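\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newcommand{\R}{\mathbb R}\newcommand{\C}{\mathbb C}\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}\newcommand{\T}{\mathbb T}\newcommand{\cO}{\mathcal O}
\newcommand{\II}{\mathrm{II}}\newcommand{\id}{\mathrm{id}}\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\re}{Re}\DeclareMathOperator{\im}{Im}\DeclareMathOperator{\pr}{pr}
\newtheorem{letthm}{Theorem}\renewcommand*{\theletthm}{\Alph{letthm}}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\theoremstyle{definition}
\newtheorem{rem}[prop]{Remark}
\newtheorem*{Quest}{Questions}
\numberwithin{equation}{section}

\begin{document}

\title[Periodic trajectories in analytic convex billiards]{Arbitrarily fast growth of the number of periodic trajectories in analytic convex billiards}
\author{Claude}
\date{Autonomous unpublished manuscript}

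\begin{abstract}
We prove that the number of periodic billiard trajectories in a real-analytic convex body can outgrow any given function of the period, even when all of them are nondegenerate. This settles for billiards, in every dimension, Arnold's question on exponential growth in analytic dynamics. Such bodies are dense in the analytic topology. In dimension at least four, the counting function can be kept above the given function for all large periods.
\end{abstract}

\maketitle

\section*{Introduction}

Let $M\subset\R^d$, $d\geq2$, be a closed hypersurface of class $C^2$ which bounds a convex body and has positive definite second fundamental form. We call $M$ a \emph{table}. The $n$-periodic billiard trajectories in $M$ are the critical points of the perimeter
\[L(x_1,\dots,x_n)=\sum_{j\in\Z/n}|x_{j+1}-x_j|\]
on the set of $x\in M^n$ with $x_{j+1}\neq x_j$ for all $j$. A trajectory is \emph{nondegenerate} if the Hessian of $L$ is nondegenerate there, which means that $1$ is not one of its multipliers. Let $P_M(n)$ be the number of nondegenerate trajectories of least period $n$, up to cyclic shift and reversal. Our subject is the following question: \emph{if $M$ is real-analytic, is $P_M(n)$ bounded by an exponential function of $n$?}

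This is the billiard case of a question that Arnold asked for analytic diffeomorphisms \cite[Problems 1989-2 and 1994-45]{Ar}. Artin and Mazur \cite{AM} had proved an exponential bound for a dense set of smooth maps. Kaloshin \cite{Ka} later showed that arbitrarily fast growth is generic in smooth Newhouse domains, and Asaoka \cite{As} found analytic Hamiltonian diffeomorphisms of the torus with such growth. Their perturbations are not available for billiards, where only the boundary may be moved. For billiards, exponential \emph{lower} bounds are known for generic smooth tables \cite{BDDGT} and for generic analytic plane tables \cite{BFLS}. To our knowledge, no analytic table with superexponential growth was known in any dimension.

We will show that such tables are dense. A set $\mathcal U$ of analytic tables is called \emph{open} if, for every $M\in\mathcal U$ and every neighborhood $U$ of $M$ in $\C^d$, one has $\Phi(M)\in\mathcal U$ for all holomorphic maps $\Phi\colon U\to\C^d$ that are real on real points and uniformly close enough to the identity. This is the analogue for hypersurfaces of the direct limit topology used in \cite{As}.

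\begin{letthm}\label{thmA}
Let $d\geq2$ and let $\nu\colon\N\to\R$ be arbitrary. There is a dense set of analytic tables $M\subset\R^d$ such that every periodic trajectory of $M$ is nondegenerate and $P_M(n)>\nu(n)$ for infinitely many $n$.
\end{letthm}

The word \emph{analytic} cannot be replaced by \emph{algebraic}, see Remark~\ref{alg}. In the smooth category, Theorem~\ref{thmA} gives a generic statement.

\begin{letthm}\label{thmB}
Let $d\geq2$, $2\leq r\leq\infty$, and let $\nu\colon\N\to\R$ be arbitrary. The tables with $P_M(n)>\nu(n)$ for infinitely many $n$ form a residual subset of the space of $C^r$ tables in $\R^d$.
\end{letthm}

We claim no novelty for the case $d=2$ of Theorem~\ref{thmB}, which follows readily from work of Kaloshin and Zhang \cite{KZ}; see also Callis \cite{Cal}.

The examples in \cite{Ka,As} grow fast along a subsequence of periods. Lower bounds at all large periods have been obtained for certain $C^1$-generic diffeomorphisms \cite{LS}. Our last theorem gives such a bound in the analytic category, for the standard counting function of a billiard \cite{Gu}.

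\begin{letthm}\label{thmC}
Let $d\geq4$ and let $\nu\colon\N\to\R$ be arbitrary. There is a dense set of analytic tables $M\subset\R^d$ such that
\[P_M(2)+P_M(3)+\dots+P_M(n)>\nu(n)\quad\text{for all sufficiently large }n.\]
\end{letthm}

The outline of the proof of Theorem~\ref{thmA} is that of \cite{As}. One creates a whole curve of $q$-periodic points by a perturbation that tends to zero as $q\to\infty$. With $q$ fixed, a far smaller perturbation leaves as many nondegenerate orbits on this curve as one likes. One then repeats with a larger $q$.

The work lies in the first step. For plane tables, curves of periodic points are produced in \cite{KZ}, but the width of analyticity is divided by $8$, so that theorem cannot be iterated. In higher dimensions there is in general no invariant curve to start from. We start instead from a closed geodesic of $M$. We move it slightly in $\R^d$, forgetting $M$, until it carries a one-parameter family of inscribed $q$-gons that meet it at equal angles. We then bend $M$ so that it contains the new curve and is orthogonal to the bisectors of these polygons. Both operations cost an arbitrarily small amount of analytic width. For Theorem~\ref{thmC} we alternate between two disjoint geodesics, so that one family can be kept intact until the period of the next is known.

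The curves are constructed in \S1, the geodesics in \S2, and the hypersurfaces in \S3. Theorems~\ref{thmA} and~\ref{thmB} are proved in \S4, and Theorem~\ref{thmC} in \S5.

\section{The construction of the curves $\gamma_q$}

For $z,w\in\C^d$ write $z\cdot w=\sum z_jw_j$. If $\re z\cdot z>0$, put $\langle z\rangle=\sqrt{z\cdot z}$, using the principal branch, and $N(z)=z/\langle z\rangle$. A holomorphic map is \emph{real} if it commutes with complex conjugation. Let $\T=\R/2\pi\Z$ and $\T_s=\{t\in\C/2\pi\Z:|\im t|<s\}$. We write $\|g\|_s$ for the supremum of $|g|$ on $\T_s$, and $\|g\|_{s,5}=\max_{j\leq5}\|g^{(j)}\|_s$.

For a closed curve $\gamma$ with $\re\gamma'\cdot\gamma'>0$, set
\[k_0(\gamma)=N(\gamma')',\qquad \lambda(\gamma)=\frac{(\gamma'\cdot\gamma')(\gamma''\cdot\gamma'')-(\gamma'\cdot\gamma'')^2}{\langle\gamma'\rangle^3}.\]
Note that $k_0\cdot\gamma'=0$ and $k_0\cdot k_0=\lambda/\langle\gamma'\rangle$. On a real curve of curvature $\kappa>0$, the vector $k_0$ points along the principal normal and $\lambda=\kappa^2|\gamma'|^3$. Thus $\lambda$ is constant exactly when the parameter is proportional to Lazutkin's parameter $\int\kappa^{2/3}ds$ \cite{La}.

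Given an integer $q\geq3$, put $h=2\pi/q$, $g^\pm(t)=g(t\pm h)$, and
\[\Delta g=\frac{g^+-g}h,\qquad\Delta^-g=\frac{g-g^-}h,\qquad[g](t)=\frac1q\sum_{j=0}^{q-1}g(t+jh).\]
To the curve $\gamma$ we attach
\[\ell=\langle\Delta\gamma\rangle,\qquad e=\frac{\Delta\gamma}\ell,\qquad k_h(\gamma)=\Delta^-e,\qquad E(\gamma)=h^{-2}\,\gamma'\cdot k_h(\gamma).\]
The vector $k_h$ bisects the angle at $\gamma(t)$ of the polygon $(\gamma(t+jh))_j$. The equation $E(\gamma)=0$ says that all these polygons are trajectories of the \emph{wire billiard} \cite{BMT} defined by $\gamma$.

\begin{prop}\label{wire}
Let $\gamma_0\colon\T_s\to\C^d$ be real and holomorphic, with $\re\gamma_0'\cdot\gamma_0'>0$ and with $\lambda(\gamma_0)$ equal to a constant $\lambda_0>0$. Let $0<s'<s$. For all large $q$ there is a real holomorphic curve $\gamma_q\colon\T_{s'}\to\C^d$ with $E(\gamma_q)=0$, such that $\|\gamma_q-\gamma_0\|_{s',5}\to0$ and $\|k_h(\gamma_q)-k_0(\gamma_0)\|_{s'}\to0$ as $q\to\infty$.
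\end{prop}

We use the Newton scheme of \cite{KZ}, which combines the method of Levi and Moser \cite{LM} with a dilation. Our point is that its estimates can be made independent of $q$, in any dimension and for any $s'<s$.

Fix $s_0\in(s',s)$ with $s_0-s'<1$. The letter $C$ and the symbol $O$ refer to constants that depend only on $\gamma_0$ and $s_0$. Say that a holomorphic curve $\gamma\colon\T_r\to\C^d$, with $s'\leq r\leq s_0$, real or not, is \emph{close} if $\|\gamma-\gamma_0\|_{r,5}<\rho$. Here $\rho>0$ is fixed so small that close curves satisfy $\re\gamma'\cdot\gamma'\geq1/C$ and $|\lambda-\lambda_0|\leq\lambda_0/4$. Put
\[\Pi=I-ee^T,\qquad b=\frac{\gamma'\cdot\Pi\gamma'^+}{h^2\ell}.\]

\begin{lem}\label{taylor}
For large $q$, every close curve satisfies $\re\ell\geq1/C$ and
\[k_h=k_0+O(h),\qquad E=-\lambda'/12+O(h),\qquad b=-\lambda/4+O(h).\]
In particular $E$, $b$ and $1/b$ are bounded by $C$, and $|[1/b]|\geq1/C$.
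\end{lem}

\begin{proof}
For small real $h$ of either sign, let $w_h=\int_0^1\gamma'(t+\tau h)\,d\tau$. Then $\ell=\langle w_h\rangle$, $e=N(w_h)$ and $e^-=N(w_{-h})$. The first four derivatives of $w_h$ in $h$ are bounded by $C$, so all Taylor remainders below are uniform. The claims on $\ell$ and $k_h$ follow at once.

Let $Q=\gamma'\cdot\gamma'$, $W=\lambda Q^{3/2}$ and $p(h)=\gamma'\cdot N(w_h)$. Since $w_h=\gamma'+h\gamma''/2+h^2\gamma'''/6+O(h^3)$, we have
\[p(h)^2=Q-\frac{Q\,(w_h\cdot w_h)-(\gamma'\cdot w_h)^2}{w_h\cdot w_h}=Q-\frac{h^2W/4+h^3W'/12}{Q+hQ'/2}+O(h^4).\]
Therefore $p(h)=Q^{1/2}-h^2\lambda/8-h^3\lambda'/24+O(h^4)$. As $h^3E=p(h)-p(-h)$, this gives the formula for $E$.

The matrix $\Pi$ is symmetric and kills $\Delta\gamma$, while $\gamma'=\Delta\gamma-h\gamma''/2+O(h^2)$ and $\gamma'^+=\Delta\gamma+h\gamma''/2+O(h^2)$. Hence $b=-\gamma''\cdot\Pi\gamma''/(4\ell)+O(h)=-\lambda/4+O(h)$. It follows that $\re(-1/b)\geq1/C$, which proves the last claim.
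\end{proof}

The following identities are those of \cite{LM} and \cite[\S2]{KZ}.

\begin{lem}\label{ident}
One has $h^2[E]=-[\ell]'$ and $[\gamma\cdot k_h]=-[\ell]$. If $a$ and $v$ are scalar functions and $a$ is $h$-periodic, then
\[DE(\gamma)(a\gamma)=aE+h^{-2}a'\,\gamma\cdot k_h,\qquad DE(\gamma)(v\gamma')=(vE)'+\Delta^-(b\,\Delta v).\]
\end{lem}

\begin{proof}
Summation by parts gives $[u\cdot\Delta^-e]=-[\Delta u\cdot e]$. The first two identities are the cases $u=\gamma'$ and $u=\gamma$.

A variation $y$ of $\gamma$ produces $\delta e=\Pi\Delta y/\ell$ and $h^2\delta E=y'\cdot k_h+\gamma'\cdot\Delta^-\delta e$. For $y=a\gamma$ we have $\delta e=0$, whence the third identity. For $y=v\gamma'$, the two expressions $\Delta y=v\Delta\gamma'+(\Delta v)\gamma'^+=v^+\Delta\gamma'+(\Delta v)\gamma'$ give
\[\delta e=ve'+(\Delta v)\frac{\Pi\gamma'^+}\ell,\qquad\delta e^-=v(e^-)'+(\Delta^-v)\frac{\Pi^-\gamma'^-}{\ell^-}.\]
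Thus $\gamma'\cdot\Delta^-\delta e=v\,\gamma'\cdot k_h'+h^2\Delta^-(b\,\Delta v)$. Adding $y'\cdot k_h=v'\,\gamma'\cdot k_h+v\,\gamma''\cdot k_h$ gives the fourth.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{wire}]
We will use that, if $[g]=0$, the function $\phi=\frac hq\sum_{j=0}^{q-1}j\,g(t+jh)$ solves $\Delta\phi=g$ and satisfies $\|\phi\|_r\leq\pi\|g\|_r$. Replacing $g$ by $g^+$ solves $\Delta^-\phi=g$ with the same bound.

Let $\gamma$ be real with $\|\gamma-\gamma_0\|_{r,5}<\rho/2$, and let $\eps=\|E(\gamma)\|_r$. The function $a=\log[\ell](0)-\log[\ell]$ is $h$-periodic and $a'=h^2[E]/[\ell]$, so $\|a\|_r+\|a'\|_r\leq Ch^2\eps$. By Lemma~\ref{ident}, the function
\[g=E+h^{-2}a'\,\gamma\cdot k_h\]
satisfies $[g]=0$, and $\|g\|_r\leq C\eps$. Solve $\Delta^-\phi=-g$, and then $\Delta v=(\phi-\mu)/b$, where $\mu=[\phi/b]/[1/b]$. The second equation is solvable because $\mu$ is $h$-periodic and chosen so that $[(\phi-\mu)/b]=0$. We obtain $\Delta^-(b\,\Delta v)=-g$ and $\|v\|_r\leq C\eps$. The variation $y=a\gamma+v\gamma'$ is real, and Lemma~\ref{ident} gives
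\[E(\gamma)+DE(\gamma)y=aE+(vE)'.\]

Let $0<\delta\leq r-s'$. By Cauchy's inequalities, $\|y\|_{r-\delta,5}\leq C\eps\delta^{-5}$, and the right side above is at most $C\eps^2\delta^{-1}$ on $\T_{r-\delta}$. Suppose that $\|y\|_{r-\delta,5}\leq\rho/4$. By Lemma~\ref{taylor}, the function $z\mapsto E(\gamma+zy)(t)$ is holomorphic and bounded by $C$ on the disc of radius $\rho/(2\|y\|_{r-\delta,5})\geq2$. Its Taylor remainder of order two at $z=1$ is therefore at most $C\|y\|_{r-\delta,5}^2$. Altogether,
\begin{equation}\label{newton}
\|y\|_{r-\delta,5}\leq C\eps\delta^{-5},\qquad\|E(\gamma+y)\|_{r-\delta}\leq C\eps^2\delta^{-10}.
\end{equation}

Iterate this step, starting from $\gamma_0$ on $\T_{s_0}$ and losing the width $\delta_j=2^{-j-1}(s_0-s')$ at step $j\geq0$. Since $\lambda(\gamma_0)$ is constant, the initial error is $\eps_0=O(h)$. For $q$ large we have $C\delta_0^{-10}\eps_0\leq2^{-11}$, and \eqref{newton} gives inductively $\eps_j\leq2^{-11j}\eps_0$, with a $j$th correction of norm at most $C\delta_0^{-5}2^{-6j}\eps_0$. For $q$ large these norms sum to less than $\rho/4$, so every step is legitimate. The limit $\gamma_q$ solves $E=0$ on $\T_{s'}$, and $\|\gamma_q-\gamma_0\|_{s',5}\to0$. The convergence of $k_h(\gamma_q)$ follows from Lemma~\ref{taylor}.
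\end{proof}

\section{Closed geodesics}

A closed geodesic is \emph{nondegenerate} if it has no nonzero periodic normal Jacobi field. By the implicit function theorem, such a geodesic persists, and remains nondegenerate, under small perturbations of the metric. When $d=2$, we regard the table itself as a simple nondegenerate closed geodesic.

\begin{prop}\label{geod}
The analytic tables that carry a simple nondegenerate closed geodesic are dense. If $d\geq4$, so are those that carry two disjoint such geodesics.
\end{prop}

For general results on generic analytic hypersurfaces, see \cite{Cl}; we prove directly what we need. Let $d\geq3$, and let $\mathbf n$, $g$ and $\II$ be the outward normal, the metric and the second fundamental form of an analytic table $M$. For an analytic function $\psi$ on $M$, the tables $M_\eps=\{x+\eps\psi(x)\mathbf n(x)\}$ converge to $M$ as $\eps\to0$. Their metrics, pulled back to $M$, are
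\begin{equation}\label{metric}
g_\eps=g+2\eps\psi\,\II+\eps^2(\psi^2|d\mathbf n|^2+d\psi^2).
\end{equation}
Consider finitely many prime closed geodesics with distinct images. We view them as a unit speed immersion $\gamma$ of a union of circles, with image $Z$. A \emph{crossing} is a pair $t\neq t'$ with $\gamma(t)=\gamma(t')$. By uniqueness of geodesics, the two velocities at a crossing are independent, so there are only finitely many crossings. Let $J$ be the Jacobi operator on normal fields along $\gamma$, that is, the second variation of the energy $\frac12\int g(\dot x,\dot x)\,dt$.

\begin{lem}\label{nondeg}
One can choose $\psi$ so that, for all small $\eps$ outside a countable set, the given curves and all their iterates are nondegenerate closed geodesics of $g_\eps$.
\end{lem}

\begin{proof}
Locally $Z$ is a finite union of analytic arcs, and the product of their ideals defines a coherent ideal sheaf. By Cartan's Theorem~A \cite{Car}, this sheaf is generated by its global sections. Hence there are analytic functions $f_1,\dots,f_l$ on $M$ that vanish on $Z$ and whose differentials span the conormal space of $Z$ at some simple point of each geodesic. Put $\psi=\sum f_j^2$.

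By \eqref{metric}, the energy of a loop $x$ near $\gamma$ changes by $\eps\int\psi\,\II(\dot x,\dot x)\,dt$, up to terms of order four in $x-\gamma$. So $\gamma$ remains geodesic, and its Jacobi operator becomes $J+\eps B$, where $B=\II(\dot\gamma,\dot\gamma)\operatorname{Hess}\psi$. The form $B$ is nonnegative, and it is definite on normal vectors along some interval of each circle.

Let $\eps$ be a nonreal complex number, and let $\xi$ be a periodic solution of $(J+\eps B)\xi=0$ along an iterate of one of the geodesics. Pairing with $\bar\xi$ and taking imaginary parts gives $\int B(\xi,\bar\xi)\,dt=0$. Thus $\xi$ vanishes on an interval, and so everywhere. Consequently, if $T_\eps$ is the monodromy of this equation along the geodesic, none of the entire functions $\det(T_\eps^m-I)$, $m\geq1$, vanishes identically.
\end{proof}

\begin{lem}\label{separate}
Suppose that $d\geq4$ and that the given geodesics are nondegenerate. One can choose $\psi$ so that their continuations to $g_\eps$ are simple and disjoint for all small $\eps\neq0$.
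\end{lem}

\begin{proof}
Let $\gamma_\eps$ be the continuation. The normal part $\xi_\psi$ of $\partial_\eps\gamma_\eps|_{\eps=0}$ solves $J\xi_\psi=-F_\psi$, where $F_\psi$ is the normal part of the $L^2$ gradient at $\gamma$ of $x\mapsto\int\psi\,\II(\dot x,\dot x)\,dt$. This equation defines $\xi_\psi$ for every smooth $\psi$, continuously for the $C^1$ norm of $\psi$. If $\psi$ vanishes on $Z$, then $F_\psi=\II(\dot\gamma,\dot\gamma)\operatorname{grad}\psi$.

Since $\dim M\geq3$, a generic choice of normal vectors $\xi(t)$ at the crossing times has the property that
\begin{equation}\label{indep}
\dot\gamma(t),\ \dot\gamma(t'),\ \xi(t)-\xi(t')\ \text{ are independent at each crossing }(t,t').
\end{equation}
Extend $\xi$ to a smooth normal field that solves the Jacobi equation near the crossing times. Then $J\xi$ is supported away from the crossings, so there is a smooth $\psi$ vanishing on $Z$ with $F_\psi=-J\xi$, that is, with $\xi_\psi=\xi$. As in \cite{BT}, replace $\psi$ by a polynomial close to it. Then $\xi_\psi$ still satisfies \eqref{indep}.

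Suppose that $\gamma_\eps(t_\eps)=\gamma_\eps(t'_\eps)$ with $t_\eps\neq t'_\eps$, for a sequence of nonzero $\eps$ tending to $0$. Since $\gamma$ is an immersion, a subsequence of $(t_\eps,t'_\eps)$ converges to a crossing $(t,t')$. By \eqref{indep}, the map $(\tau,\tau',\eps)\mapsto\gamma_\eps(\tau)-\gamma_\eps(\tau')$ has injective differential at $(t,t',0)$. That point is therefore an isolated zero of the map, a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{geod}]
If $d=3$, the table has a simple closed geodesic \cite{CC}, and Lemma~\ref{nondeg} applies. Let $d\geq4$. Every closed Riemannian manifold has a closed geodesic \cite{LF}, and by Lemma~\ref{nondeg} we may assume that ours is nondegenerate together with its iterates. A theorem of Fet \cite{Fe} states that a metric on a sphere all of whose closed geodesics, iterates included, are nondegenerate has at least two geometrically distinct closed geodesics. So ours cannot be the only one. Apply Lemma~\ref{nondeg} to two of them, and then Lemma~\ref{separate}.
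\end{proof}

\section{Realization on a hypersurface}

Throughout this section, $M$ is an analytic table with the origin in its interior, and $c_\alpha\colon\T\to M$ are disjoint simple nondegenerate closed geodesics, indexed by $\alpha\in\{0\}$ or by $\alpha\in\{0,1\}$. Their curvature in $\R^d$ is positive, and we parametrize them so that $\lambda(c_\alpha)$ is constant.

We first choose neighborhoods of $M$ to which functions on $\T_s$ extend with no loss of width. By Cartan's Theorem~B \cite{Car}, an analytic function given near a compact analytic submanifold of $\R^d$ has the same $1$-jet along it as some analytic function on all of $\R^d$. We may therefore choose the following analytic maps on $\R^d$:
\begin{enumerate}
\item[1.] a complex-valued $\zeta_0$ with $\zeta_0(c_\alpha(t))=e^{it}$ for each $\alpha$;
\item[2.] a map $\omega$ to $\R^d$ that vanishes on the curves, with $D\omega(c_\alpha(t))$ equal to the orthogonal projection onto $c_\alpha'(t)^\perp$;
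\item[3.] real functions $\chi_\alpha$ with the $1$-jet of the constant $1$ along $c_\alpha$, and with zero $1$-jet along the other curve, if there is one.
\end{enumerate}
Put $\zeta=2\zeta_0/(1+|\zeta_0|^2)$. Then $\zeta(c_\alpha(t))=e^{it}$, and $|\zeta|\leq1$ on $\R^d$. Let $\pr$ be the nearest point projection onto $M$. The maps $\zeta$, $\omega$, $\chi_\alpha$ and $\pr$ extend holomorphically to a complex neighborhood of $M$, and so does $\zeta^*(z)=\overline{\zeta(\bar z)}$.

Fix $\Lambda>\max|c_\alpha'|$. Choose $\sigma>0$ so small that these extensions are defined within distance $2\Lambda\sigma$ of $M$, and that the $c_\alpha$ are holomorphic on $\T_\sigma$ with $|c_\alpha'|<\Lambda$. For $0<s\leq\sigma$, set
\[U_s=\{z\in\C^d:\operatorname{dist}(z,M)<\Lambda s,\ |\zeta(z)|<e^s,\ |\zeta^*(z)|<e^s\}.\]
This open set contains $M$ and $c_\alpha(\T_s)$, and $U_{s'}$ is relatively compact in $U_s$ for $s'<s$. Let $\cO_s$ be the space of real holomorphic maps $U_s\to\C^d$, with the topology of locally uniform convergence. For $g=\sum g_le^{ilt}$ holomorphic on $\T_s$, with scalar, vector or matrix values, put
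\[Xg=\sum_{l\geq0}g_l\zeta^l+\sum_{l>0}g_{-l}(\zeta^*)^l.\]
Since $|g_l|\leq\|g\|_re^{-|l|r}$ for all $r<s$, the series converges on $U_s$, and $X$ is continuous for locally uniform convergence. It preserves reality, and $(Xg)\circ c_\alpha=g$.

\begin{lem}\label{extend}
Let $g$ and $A$ be real holomorphic maps on $\T_s$, with values in vectors and in $d\times d$ matrices, such that $Ac_\alpha'=g'$. There is $G\in\cO_s$, depending linearly and continuously on $(g,A)$, with $G\circ c_\alpha=g$ and $DG\circ c_\alpha=A$.
\end{lem}

\begin{proof}
The matrix $A_1=A-D(Xg)\circ c_\alpha$ kills $c_\alpha'$, so $A_1\,(D\omega\circ c_\alpha)=A_1$. Take $G=Xg+(XA_1)\,\omega$.
\end{proof}

If $\Phi(M)$ is a table, the curves $x(t)$ in $M$ that $\Phi$ maps to geodesics with constant $\lambda$ are the solutions of
\begin{equation}\label{ode}
\nabla_{\dot x}\dot x=-\frac23\,\frac{(\nabla_{\dot x}\II)(\dot x,\dot x)}{\II(\dot x,\dot x)}\,\dot x.
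\end{equation}
Here the metric, its connection $\nabla$, and $\II$ are pulled back from $\Phi(M)$. Indeed, along a geodesic one has $\lambda=\II(\dot x,\dot x)^2/|\dot x|$, and differentiating $\log\lambda$ gives \eqref{ode}. The coefficients of \eqref{ode} are analytic functions of $x$, of $\dot x\neq0$, and of the $3$-jet of $\Phi$ at $x$. They extend holomorphically to a neighborhood of the compact set where this jet is that of the identity and $(x,\dot x)=(c_\alpha(t),c_\alpha'(t))$ with $t\in\T$.

Call $\Phi\in\cO_s$ \emph{admissible} if $\|\Phi-\id\|_{C^3(U_s)}<\eta$. We fix $\sigma$ and $\eta$ so small that every admissible $\Phi\in\cO_s$, $s\leq\sigma$, has these properties:
\begin{enumerate}
\item[1.] $\Phi$ maps $M$ diffeomorphically onto a table with the origin in its interior;
\item[2.] $\gamma=\Phi\circ c_\alpha$ satisfies $\re\gamma'\cdot\gamma'>0$ on $\T_s$;
\item[3.] for $t\in\T_s$, the point $(c_\alpha(t),c_\alpha'(t))$ and the $3$-jet of $\Phi$ at $c_\alpha(t)$ lie in the domain of holomorphy of \eqref{ode} just described.
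\end{enumerate}

We say that $c_\alpha$ is \emph{straight} for $\Phi$ if $\Phi\circ c_\alpha$ is a nondegenerate closed geodesic of $\Phi(M)$ with constant $\lambda$. We say that $\Phi$ is \emph{adapted} if it is admissible and each $c_\alpha$ is straight for it. For instance, the identity is adapted. An embedded curve $c\colon\T\to M$ is \emph{$q$-periodic} for $\Phi$ if, for every $t\in\T$, the points $\Phi(c(t+2\pi j/q))$ form a periodic trajectory of $\Phi(M)$. This property depends only on the $1$-jet of $\Phi$ along $c$.

\begin{lem}\label{create}
Let $\Phi\in\cO_s$ be admissible, let $c_\alpha$ be straight for $\Phi$, and let $s'<s$. Let $\chi$ be a real holomorphic function on $U_s$ with the $1$-jet of $1$ along $c_\alpha$. There are maps $G_q\to0$ in $\cO_{s'}$ such that, for all large $q$, the curve $c_\alpha$ is $q$-periodic for $\Phi+\chi G_q$.
\end{lem}

\begin{proof}
Write $c=c_\alpha$ and $\gamma_0=\Phi\circ c$, and let $\gamma_q$ be given by Proposition~\ref{wire}. Put $u=k_0(\gamma_0)$ and $u_q=k_h(\gamma_q)$. Then $u\cdot\gamma_0'=u_q\cdot\gamma_q'=0$, and $u\cdot u$ is bounded away from zero on $\T_{s'}$. The matrices
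\[B_q=I+\frac{(\gamma_q'-\gamma_0')\,\gamma_0'^T}{\gamma_0'\cdot\gamma_0'},\qquad A_q=B_q+\frac{u_q\,(u-B_q^Tu_q)^T}{u_q\cdot u_q}\]
tend to $I$ uniformly on $\T_{s'}$, and they satisfy $A_q\gamma_0'=\gamma_q'$ and $A_q^Tu_q=u$. Lemma~\ref{extend} provides $G_q\to0$ with
\[G_q\circ c=\gamma_q-\gamma_0,\qquad DG_q\circ c=(A_q-I)\,(D\Phi\circ c).\]

The map $\Psi=\Phi+\chi G_q$ satisfies $\Psi\circ c=\gamma_q$ and $D\Psi\circ c=A_q\,(D\Phi\circ c)$. Since $\gamma_0$ is a geodesic, $u$ is normal to $\Phi(M)$. So for real $t$ and $\xi\in T_{c(t)}M$,
\[u_q\cdot D\Psi\,\xi=u\cdot D\Phi\,\xi=0.\]
Thus the bisector $u_q(t)$ is normal to $\Psi(M)$ at $\gamma_q(t)$, which is the law of reflection.
\end{proof}

After such a perturbation the closed geodesic has moved. The next lemma puts it back on $c_\alpha$ by changing only the parametrization of the table.

\begin{lem}\label{straight}
Let $\Phi\in\cO_s$ be admissible, let $c_\alpha$ be straight for $\Phi$, and let $s'<s$. Suppose that $\Phi_j\to\Phi$ in $\cO_s$. There are maps $R_j\in\cO_{s'}$, converging uniformly to the identity, such that for all large $j$:
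\begin{enumerate}
\item[1.] $R_j$ restricts to a diffeomorphism of $M$ which fixes the other curve pointwise, if there is one;
\item[2.] $c_\alpha$ is straight for $\Phi_j\circ R_j$.
\end{enumerate}
\end{lem}

\begin{proof}
By nondegeneracy, there are curves $\tilde c_j\colon\T\to M$, converging to $c_\alpha$ in $C^1$, such that $\Phi_j\circ\tilde c_j$ is a nondegenerate closed geodesic of $\Phi_j(M)$ with constant $\lambda$. They solve \eqref{ode} for $\Phi_j$. By analytic continuation, $c_\alpha$ solves \eqref{ode} for $\Phi$ on all of $\T_s$.

Fix $s''\in(s',s)$. Solutions of a holomorphic differential equation depend continuously on the equation and on the initial data, over any compact rectangle of complex times. Hence, for large $j$, the curve $\tilde c_j$ extends to $\T_{s''}$, and it converges to $c_\alpha$ uniformly there. Put
\[V_j=\chi_\alpha\,X(\tilde c_j-c_\alpha),\qquad R_j(z)=z+\pr(z+V_j(z))-\pr(z).\]
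Then $V_j\to0$ in $\cO_{s''}$, so $R_j$ is defined on $U_{s'}$ for large $j$ and tends uniformly to the identity. On $M$ we have $R_j=\pr\circ(\id+V_j)$. This is a diffeomorphism of $M$ for large $j$, it sends $c_\alpha$ to $\tilde c_j$, and it fixes the other curve because $\chi_\alpha$ vanishes there.
\end{proof}

Note that $\Phi_j\circ R_j$ is defined on $U_{s'}$ for large $j$, and converges to $\Phi$ in $\cO_{s'}$.

\section{Nondegeneracy and the proofs of Theorems A and B}

We keep the notation of \S3. In the next three lemmas, $\Phi\in\cO_s$ maps $M$ diffeomorphically onto a table with the origin in its interior. We identify trajectories of $\Phi(M)$ with critical points of $L\circ\Phi$ on $M^n$.

\begin{lem}\label{hess}
Let $x=(x_1,\dots,x_n)$ be a periodic trajectory for $\Phi$. Let $f$ be an analytic function on $M$ which, at each $x_j$, vanishes together with its differential and has positive definite Hessian. For all small $\eps\neq0$, the point $x$ is a nondegenerate trajectory for $(1+\eps f)\Phi$.
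\end{lem}

\begin{proof}
The $1$-jets of $\Phi$ at the $x_j$ are unchanged, so $x$ remains critical. Let $e_j$ be the unit vector from $\Phi(x_j)$ to $\Phi(x_{j+1})$. The Hessian of the perimeter becomes $H_0+\eps H_1$, where
\[H_1(\xi,\xi)=\sum_j\big((e_{j-1}-e_j)\cdot\Phi(x_j)\big)\operatorname{Hess}_{x_j}f(\xi_j,\xi_j).\]
The vector $e_{j-1}-e_j$ is a positive multiple of the outward normal at $\Phi(x_j)$, and the origin lies inside the table. So $H_1$ is positive definite, and $\det(H_0+\eps H_1)$ is a nonzero polynomial in $\eps$.
\end{proof}

For a finite set $F\subset M$, the polynomial $p_F(z)=\prod_{v\in F}(z-v)\cdot(z-v)$ satisfies the hypothesis on $f$ at each point of $F$.

\begin{lem}\label{break}
Let $c$ be $q$-periodic for $\Phi$, and let $\chi$ be a real holomorphic function on $U_s$ that is positive on $c$. For every integer $K$ there is a real polynomial $p$ such that, for all small $\eps\neq0$, the table defined by $(1+\eps\chi p)\Phi$ has $P(q)\geq K$.
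\end{lem}

\begin{proof}
Take $K$ distinct values of $t$ in $[0,2\pi/q)$. The corresponding trajectories have $Kq$ distinct vertices, which form a set $F$. Apply Lemma~\ref{hess} with $f=\chi p_F$.
\end{proof}

The smooth version of the next lemma is due to Petkov and Stoyanov \cite{PS}. In the analytic case it follows quickly from Lemma~\ref{hess}.

\begin{lem}\label{bumpy}
For every $m$ there are arbitrarily small real polynomials $Y$ of degree at most $2m$ such that all $n$-periodic trajectories for $(1+Y)\Phi$ with $n\leq m$ are nondegenerate.
\end{lem}

\begin{proof}
Let $\mathcal B$ be a small open ball about $0$ in the space of these polynomials, and fix $n\leq m$. Let $\Sigma\subset\mathcal B\times M^n$ be the set of pairs $(Y,x)$ such that $x$ is a trajectory for $(1+Y)\Phi$, and let $\Sigma^0\subset\Sigma$ be the part where it is nondegenerate. Both sets are globally subanalytic. The projection $\Sigma^0\to\mathcal B$ is a local diffeomorphism, so $\dim\Sigma^0\leq\dim\mathcal B$.

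Let $(Y,x)\in\Sigma$, and let $F$ be the set of vertices of $x$. Lemma~\ref{hess}, applied to $(1+Y)\Phi$ with $f=p_F/(1+Y)$, shows that $(Y+\eps p_F,x)\in\Sigma^0$ for small $\eps\neq0$. Hence $\Sigma\smallsetminus\Sigma^0$ lies in the frontier $\overline{\Sigma^0}\smallsetminus\Sigma^0$. The frontier of a nonempty globally subanalytic set has smaller dimension than the set, and projections do not raise dimension \cite{DM}. So the projection of $\Sigma\smallsetminus\Sigma^0$ is nowhere dense in $\mathcal B$. The same is then true of the union of these projections over $n\leq m$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmA}]
Let $\mathcal U$ be a nonempty open set of analytic tables. By Proposition~\ref{geod}, it contains a table $M$ to which \S3 applies, with a single curve $c_0$. Decreasing $\eta$, we may assume that $\Phi(M)\in\mathcal U$ for all admissible $\Phi\in\cO_{\sigma/2}$. Fix a sequence $\sigma=s_0>s_1>\cdots$ with limit $\sigma/2$.

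Starting from $\Phi_0=\id$ and $\eps_0=\eta/4$, we will construct adapted maps $\Phi_m\in\cO_{s_m}$, integers $q_1<q_2<\cdots$, and numbers $\eps_m>0$ such that
\begin{equation}\label{cauchy}
\|\Phi_m-\Phi_{m-1}\|_{C^3(U_{s_m})}<\eps_{m-1},\qquad\eps_m<\eps_{m-1}/2.
\end{equation}
We also require that every $\Psi$ within $2\eps_m$ of $\Phi_m$ in $C^2(M)$ satisfy:
\begin{enumerate}
\item[(a$_m$)] $P_{\Psi(M)}(q_m)>\nu(q_m)$;
\item[(b$_m$)] every trajectory $x\in M^n$ for $\Psi$ with $n\leq m$ and $|x_{j+1}-x_j|\geq1/m$ for all $j$ is nondegenerate.
\end{enumerate}
Both conditions are open in $C^2(M)$, the first by the implicit function theorem and the second by compactness. So it suffices to verify them for $\Phi_m$ itself, and then to take $\eps_m$ small. Note also that \eqref{cauchy} makes $\Phi_m$ admissible.

Suppose that $\Phi_{m-1}$ is constructed, and choose $s_{m-1}>s'>s''>s_m$. Lemma~\ref{create}, with $\chi=1$, gives maps converging to $\Phi_{m-1}$ in $\cO_{s'}$ as $q\to\infty$, for which $c_0$ is $q$-periodic. To the $q$th of them apply Lemma~\ref{break}, with $\chi=1$ and $K>\nu(q)$, and then Lemma~\ref{bumpy}. These two perturbations are chosen after $q$ and can be as small as we wish. We take them so small that the $K$ trajectories survive the second one, and that the resulting maps $\Psi_q$ still converge to $\Phi_{m-1}$ in $\cO_{s'}$.

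By Lemma~\ref{straight}, there are maps $\Psi_q\circ R_q\to\Phi_{m-1}$ in $\cO_{s''}$ which define the same tables as the $\Psi_q$, and for which $c_0$ is straight. For $q$ large, $\Phi_m=\Psi_q\circ R_q$ and $q_m=q$ have all the required properties.

By \eqref{cauchy}, the $\Phi_m$ converge on $U_{\sigma/2}$ to an admissible map $\Phi$, which lies within $2\eps_m$ of each $\Phi_m$. The table $\Phi(M)$ belongs to $\mathcal U$, and $\Phi$ satisfies (a$_m$) and (b$_m$) for all $m$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmB}]
For each $n_0$, the set of $C^r$ tables with $P_M(n)>\nu(n)$ for some $n\geq n_0$ is open. It is dense by Theorem~\ref{thmA}, because analytic tables are $C^r$-dense and the analytic topology is finer than the $C^r$ topology. Take the intersection over $n_0$.
\end{proof}

\begin{rem}\label{alg}
For an analytic table, the nondegenerate $n$-periodic trajectories form a discrete globally subanalytic set, so $P_M(n)$ is always finite. Suppose now that $M$ lies in the zero set of a polynomial $f$ of degree $D$ whose gradient does not vanish on $M$. Each nondegenerate trajectory then gives a simple solution of the $(d+2)n$ equations
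\begin{gather*}
f(x_j)=0,\qquad\ell_j^2=(x_{j+1}-x_j)\cdot(x_{j+1}-x_j),\\
\ell_j(x_j-x_{j-1})-\ell_{j-1}(x_{j+1}-x_j)=\mu_j\operatorname{grad}f(x_j)
\end{gather*}
in the unknowns $x_j$, $\ell_j$, $\mu_j$. As in \cite{AM}, B\'ezout's theorem gives $P_M(n)\leq D^{(d+2)n}$.
\end{rem}

\section{Alternating geodesics and the proof of Theorem C}

In the proof of Theorem~\ref{thmA}, the number of trajectories of period $q_m$ is fixed before $q_{m+1}$ is chosen, so nothing is gained between $q_m$ and $q_{m+1}$. With two disjoint geodesics we can make these choices in the opposite order.

\begin{proof}[Proof of Theorem~\ref{thmC}]
Given a nonempty open set $\mathcal U$, use Proposition~\ref{geod} to find $M\in\mathcal U$ to which \S3 applies with two curves. Indices of $c_\alpha$ and $\chi_\alpha$ will be read modulo $2$. Choose $\eta$, $s_m$, $\Phi_0$ and $\eps_0$ as in the proof of Theorem~\ref{thmA}.

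For $m\geq1$ we will construct adapted maps $\Phi_m\in\cO_{s_m}$ and numbers $\eps_m$ satisfying \eqref{cauchy}, integers $q_1<q_2<\cdots$, embedded curves $\hat c_m\colon\T\to M$, and real holomorphic functions $\hat\chi_m$ on $U_{s_m}$, such that:
\begin{enumerate}
\item[1.] $\hat c_m$ is $q_m$-periodic for $\Phi_m$;
\item[2.] $\hat\chi_m$ has the $1$-jet of $1$ along $c_{m+1}$, and zero $1$-jet along $\hat c_m$;
\item[3.] if $m\geq2$, every $\Psi$ within $2\eps_m$ of $\Phi_m$ in $C^2(M)$ satisfies
\[P_{\Psi(M)}(q_{m-1})>\max_{n\leq q_m}\nu(n).\]
\end{enumerate}
For $m=0$ we take $\hat\chi_0=1$, and there is no curve $\hat c_0$.

Suppose that stage $m$ is complete, and choose $s_m>s'>s''>s'''>s_{m+1}$. Apply Lemma~\ref{create} to $\Phi_m$ and $c_{m+1}$, with $\chi=\hat\chi_m$. We obtain maps $\Phi_m+\hat\chi_mG_q\to\Phi_m$ in $\cO_{s'}$ for which $c_{m+1}$ is $q$-periodic. If $m\geq1$, these maps have the same $1$-jet as $\Phi_m$ along $\hat c_m$, so $\hat c_m$ is still $q_m$-periodic for them.

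If $m\geq1$, we next apply Lemma~\ref{break} to $\hat c_m$, with $\chi=1-\hat\chi_m$ and $K>\max_{n\leq q}\nu(n)$. We take these perturbations so small that the resulting maps $\Psi_q$ still converge to $\Phi_m$. Since $1-\hat\chi_m$ has zero $1$-jet along $c_{m+1}$, that curve is $q$-periodic for $\Psi_q$. If $m=0$, we simply put $\Psi_q=\Phi_0+G_q$.

Now use Lemma~\ref{straight} twice. Applied to $c_m$, it gives $R_q$, fixing $c_{m+1}$, such that $\Psi_q\circ R_q\to\Phi_m$ in $\cO_{s''}$. For this map, $c_m$ is straight and $c_{m+1}$ is still $q$-periodic. Applied to $c_{m+1}$, the lemma then gives $R_q'$, fixing $c_m$, such that $\Psi_q\circ R_q\circ R_q'\to\Phi_m$ in $\cO_{s'''}$. For this map both curves are straight. Take $q$ large, and put
\[q_{m+1}=q,\quad\Phi_{m+1}=\Psi_q\circ R_q\circ R_q',\quad\hat c_{m+1}=(R_q'|_M)^{-1}\circ c_{m+1},\quad\hat\chi_{m+1}=\chi_m\circ R_q'.\]
Property 1 holds by construction. Property 2 holds because $R_q'$ fixes $c_m=c_{m+2}$ and sends $\hat c_{m+1}$ to $c_{m+1}$. The tables $\Phi_{m+1}(M)$ and $\Psi_q(M)$ coincide, so property 3 holds once $\eps_{m+1}$ is small enough. This completes the induction.

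The limit $\Phi$ of the $\Phi_m$ on $U_{\sigma/2}$ defines a table $M'=\Phi(M)$ in $\mathcal U$. Given $n\geq q_1$, choose $m\geq2$ with $q_{m-1}\leq n\leq q_m$. By property 3,
\[P_{M'}(2)+\dots+P_{M'}(n)\geq P_{M'}(q_{m-1})>\nu(n).\qedhere\]
\end{proof}

\begin{rem}
The hypothesis $d\geq4$ was used only to find two disjoint geodesics. They do not exist when $d=3$, since any two closed geodesics on a positively curved sphere meet. Also, unlike Theorem~\ref{thmA}, Theorem~\ref{thmC} does not assert that all periodic trajectories are nondegenerate; the degenerate ones are simply not counted.
\end{rem}

\begin{Quest}
Does Theorem~\ref{thmC} hold for $d=2$ and $d=3$? Is there an analytic table for which $P_M(n)$ itself exceeds $\nu(n)$ for every large $n$? Is fast growth residual in the Banach spaces of tables of a fixed analytic width considered in \cite{BFLS}?
\end{Quest}

\end{document}
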